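\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=30mm]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{propo}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{corol}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theor]{Definition}
\newtheorem{examp}[theor]{Example}
\newtheorem{remar}[theor]{Remark}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\HC}{\mathcal H}
\newcommand{\CL}{\mathcal C}
\newcommand{\UB}{\mathbf U}
\newcommand{\cl}{\mathfrak l}

\begin{document}
\title{Character Levels and Random Clifford Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a one-dimensional brickwork circuit of random two-qubit Clifford gates on $n$ qubits is exponentially close, in total variation, to a uniformly random Clifford operation after $O(n)$ layers. More precisely, for each fixed prime power $q$, the corresponding random walk on $\Sp_{2n}(q)$ has $\varepsilon$-mixing time of order $n+\log(1/\varepsilon)$. Spectral gap estimates give only $O(n^2)$, and the $L^2$ mixing time is indeed at least quadratic. The proof uses character levels to bound the Fourier transform of any dense and spread measure on $\Sp_{2n}(q)$, and an entropy argument on flags to extract such a measure from the circuit.
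\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lay out $n$ cards in a row and shuffle them in layers. In odd layers each of the pairs $(1,2),(3,4),\ldots$ is swapped with probability $1/2$, and in even layers the same is done to $(2,3),(4,5),\ldots$. Every element of the symmetric group can be produced by $n$ such layers. A \emph{random} element cannot, because each card moves diffusively and needs about $n^2$ layers to cross the row. So the depth needed to reach the whole group is much smaller than the depth needed to randomize it.

For the finite symplectic groups, the same construction is a standard model in quantum information theory. Let $V=V_1\perp\cdots\perp V_n$ be an orthogonal sum of symplectic planes over $\FF_q$, called \emph{sites}, and let $G=\Sp(V)=\Sp_{2n}(q)$. A \emph{gate on the bond $i$}, where $1\le i\le n-1$, is a uniformly random element of $G_i:=\Sp(V_i\oplus V_{i+1})$. The \emph{layer} $L_t$ is a product of gates, one on each bond $i\equiv t \pmod 2$, and all gates are independent. The \emph{brickwork circuit of depth $t$} is
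$$X_t=L_1L_2\cdots L_t .$$
Let $\mu_t$ be its law, and let $d(t)$ be the total variation distance from $\mu_t$ to the uniform measure on $G$. When $q=2$, $X_t$ is a random nearest-neighbour Clifford circuit on $n$ qubits, taken modulo Pauli operators. Here too every element of the group is a circuit of depth $O(n)$, see \cite{BM}.

\smallskip
Is a random circuit of linear depth already uniform? Polynomial mixing bounds for walks generated by Clifford gates go back to \cite{DLT}. Later work estimates the spectral gap, see e.g.\ \cite{H}, and Baer and Haah \cite{BaH} have recently obtained gaps for brickwork circuits that do not depend on $n$. A constant gap gives mixing in $O(\log|G|)=O(n^2)$ layers, which is the best bound known to us. Linear depth is known to be enough for the action on a single vector, by the domain wall calculations of \cite{NVH,HJ}. Peres and Sly \cite{PeS} proved the optimal bound for adjacent row operations in the unitriangular group over $\FF_2$, using the triangular structure. Row operations between arbitrary pairs of rows are studied in \cite{BH,PiS}.

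The obstacle in the present problem is that mixing in $L^2$ really does take at least order $n^2$ layers (Example \ref{l2}). Fourier analysis of $\mu_t$ through the Plancherel formula therefore cannot give anything better. We show that the obstruction lives on an exponentially rare event, and determine the order of the mixing time.

\begin{theor}\label{main}
Let $q$ be a prime power. There are $C,c>0$, depending only on $q$, such that the following hold for all $n\ge3$.
\begin{enumerate}[\rm(i)]
\item If $t\ge Cn$, then $\mu_t(g)\ge(1-e^{-ct})/|G|$ for every $g\in G$. In particular $d(t)\le e^{-ct}$.
\item $d(t)\ge 3/4$ for $t\le n-2$, and $d(t)\ge q^{-2}(q^2+1)^{-t}$ for all $t$.
\end{enumerate}
Hence for $0<\varepsilon\le1/2$ the least $t$ with $d(t)\le\varepsilon$ is $\Theta(n+\log(1/\varepsilon))$.
\end{theor}

\begin{corol}\label{cliff}
A brickwork circuit of uniformly random two-qubit Clifford gates on a line of $n\ge3$ qubits needs depth $\Theta(n+\log(1/\varepsilon))$ to come within total variation distance $\varepsilon\le 1/2$ of the uniform measure on the Clifford group modulo scalars.
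\end{corol}

Theorem \ref{main}(i) rests on two further results. The first concerns a general class of measures on $G$. Write $(x,y)$ for the symplectic form, and fix a nontrivial additive character $\psi$ of $\FF_q$. For $q$ even and $a\in\FF_q^\times$, let $\Omega_a$ be the $G$-set of functions $\lambda:V\to\{\pm1\}$ with
$$\lambda(x+y)=\lambda(x)\lambda(y)\psi(a(x,y)).$$

\begin{defi}
A probability measure $\nu$ on $G$ is \emph{$\delta$-spread} if
\begin{enumerate}[\rm(a)]
\item $\nu(g)\le q^{\delta n^2}/|G|$ for all $g\in G$;
\item $\nu\{g: gu=u'\}\le q^{-nd/2}$ for all linearly independent $d$-tuples $u,u'\in V^d$ with $d\le n/4$;
\item when $q$ is even, $\nu\{g:g\lambda=\lambda'\}\le q^{-n/2}$ for all $a$ and all $\lambda,\lambda'\in\Omega_a$.
\end{enumerate}
\end{defi}

\begin{theor}\label{fourier}
There is an absolute constant $\delta_0>0$ such that, for large $n$, every $\delta_0$-spread measure $\nu$ and every irreducible representation $\rho$ of $G$ satisfy
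$$\|\rho(\nu)\|\le(\dim\rho)^{-1/10^5}.$$
\end{theor}

The proof uses the method of character levels of Guralnick, Larsen and Tiep \cite{GLT1,GLT2}; see also \cite{GH}. A character of high level has very large degree. For a character of low level, \cite[\S7]{GLT1} bounds a value by taking a high power, embedding it in a tensor power of the Weil character, and using that there are only $q^{O(t^2)}$ orbits on $t$-tuples of vectors. Our measures are far from being class functions, so we apply this idea to matrix coefficients.

The closest earlier result is due to Evra, Kindler and Lifshitz \cite{EvKL}, who proved bounds of this kind for global subsets of $\mathrm{SL}_n(q)$ from the hypercontractive inequality of \cite{ElKL}. We use instead the fact, familiar from \cite{GNW}, that invariant tensors are combinations of stabilizer states.

\smallskip
The second result supplies condition (a), once a rare event is removed.

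\begin{theor}\label{dense}
For every $q$ and $\delta>0$ there are $C,c>0$ such that, for large $n$ and all $t\ge Cn$, every $A\subseteq G$ with $|A|\le q^{-\delta n^2}|G|$ has $\mu_t(A)\le e^{-cn}$.
\end{theor}

To prove it, we find a period during which the entropy of the circuit grows slowly. As in \cite{KV}, slow growth forces approximate invariance. This lets us replace most of the circuit by uniform gates on large blocks of sites. The resulting walk on flags is then compared with a $\GL(V)$-invariant walk of the type studied by Diaconis and Ram \cite{DR}.

\smallskip
Throughout, $n\ge 3$, $V_S=\bigoplus_{i\in S}V_i$ and $F_i=V_1\oplus\cdots\oplus V_i$. Representations are unitary, and $\rho(\nu)=\sum_g\nu(g)\rho(g)$ is measured in the operator norm. The uniform measure on a subgroup $K$ is $\UB_K$. We write $\HC_j=\ell^2(V^j)$, with its permutation action of $G$ and inner product $\langle\,,\rangle$, and $\tau$ for the character of $\HC_1$. Implied constants may depend on $q$, and any other dependence is shown by a subscript.

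\section{Preliminaries}

For $v\in V^t=\FF_q^t\otimes V$, let $R(v)$ be the smallest subspace $R\le\FF_q^t$ with $v\in R\otimes V$. Its annihilator is the space of linear relations among $v_1,\ldots,v_t$. The first lemma is the counterpart of \cite[Lemma 2.4]{GLT1}.

\begin{lemma}\label{orbits}
Let $t\le n/2$, $v\in V^t$ and $r=\dim R(v)$.
\begin{enumerate}[\rm(i)]
\item The orbit $Gv$ consists of all $v'$ with $R(v')=R(v)$ and with the same Gram matrix as $v$. There are at most $q^{3t^2/2}$ orbits on $V^t$.
\item $|Gv|\ge q^{2nr-r^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The description of the orbits is Witt's lemma. There are at most $q^{t^2}$ subspaces of $\FF_q^t$ and at most $q^{t^2/2}$ Gram matrices, which gives (i). The number of independent $r$-tuples with a given Gram matrix is at least $\prod_{i=0}^{r-1}(q^{2n-i}-q^i)\ge\prod_{i=0}^{r-1}q^{2n-i-1}$, which gives (ii).
\end{proof}

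Let $l<m<r$, and let $h$ be uniform in $\Sp(V_{l+1}\oplus\cdots\oplus V_r)$. This group is transitive on the nonzero vectors of its natural module, so
\begin{equation}\label{avg}
\EE\,1_{hF_m}=(1-\alpha)1_{F_l}+\alpha1_{F_r},\qquad \alpha=\frac{q^{2(m-l)}-1}{q^{2(r-l)}-1}\le q^{-2(r-m)}.
\end{equation}
For a single gate, $\alpha=1/(q^2+1)$. The next lemma is essentially the calculation of \cite{NVH,HJ}.

\begin{lemma}\label{one}
There is an even $t_0=O(n)$ with the following property. Let $X$ be a product of $t_0$ consecutive layers, possibly multiplied on both sides by elements independent of them. Then
$$\PP(Xv=v')\le4q^{-2n},\qquad \PP(X\lambda=\lambda')\le4q^{-2n}$$
for all nonzero $v,v'\in V$ and, if $q$ is even, all $\lambda,\lambda'\in\Omega_a$.
\end{lemma}

\begin{proof}
By conditioning we may ignore the outer factors. Let $\Pi$ be the projection of $\HC_1$ onto its $G$-invariants, and consider the unit vectors $\phi_S=q^{-|S|}1_{V_S}$. Averaging over $G_i$ fixes $\phi_S$ unless exactly one of $i,i+1$ lies in $S$. In that case the computation \eqref{avg} sends $\phi_S$ to
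$$\frac{q}{q^2+1}\bigl(\phi_{S\cup\{i,i+1\}}+\phi_{S\smallsetminus\{i,i+1\}}\bigr).$$
So if $S$ is nonempty and proper, two consecutive layers send $\phi_S$ to a nonnegative combination of the $\phi_{S'}$ of total weight at most $4/5$. The two remaining vectors $\phi_S$ are $G$-invariant.

Two consecutive layers map $\HC_1$ into the invariants of $\prod_i\Sp(V_i)$, and these are spanned by the $\phi_S$. The Gram matrix of the $\phi_S$ is the $n$th tensor power of $\left(\begin{smallmatrix}1&1/q\\1/q&1\end{smallmatrix}\right)$, so its eigenvalues are at least $2^{-n}$. Hence the coefficients of a unit vector in their span have $\ell^1$-norm at most $2^n$. It follows that
$$\|\EE X-\Pi\|\le2^n(4/5)^{t_0/2-1}\le q^{-2n}$$
on $\HC_1$, for a suitable $t_0=O(n)$. Applying this to the indicators of $v$ and $v'$ gives the first bound.

Distinct elements of $\Omega_a$ differ by a nontrivial character of $V$, so they are orthogonal. Thus $\PP(X\lambda=\lambda')=\langle\EE X\lambda,\lambda'\rangle/|V|$. The defining relation gives $(\sum_x\lambda(x))^2=|V|$, and so $\|\Pi\lambda\|^2\le1+(q^n+1)^2/(q^{2n}-1)\le3$. The second bound follows.
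\end{proof}

We write $H$ for entropy and $D(\cdot\|\cdot)$ for relative entropy, with natural logarithms. We use the chain rule, the data processing inequality, and Pinsker's inequality $\|p-p'\|_1\le\sqrt{2D(p\|p')}$, see \cite{CT}. We also need the standard relations
\begin{gather}
\EE_{\mathbf P}f\le D(\mathbf P\|\mathbf Q)+\log\EE_{\mathbf Q}e^f,\label{dv}\\
D(p\,\|\,p*\UB_K)=H(p*\UB_K)-H(p),\label{coset}
\end{gather}
the latter for a probability measure $p$ on $G$ and a subgroup $K$.

\section{Character level in finite symplectic groups}

If $q$ is odd, let $\omega_1,\omega_2$ be the two reducible Weil characters of $G$. They have degree $q^n$ and satisfy $|\omega_i|^2=\tau$. If $q$ is even, let $\omega_1=\tau$, and let $\omega_2$ be the character $g\mapsto(-q)^{\dim\ker(g-1)}$. Then $|\omega_i|^2=\tau^2$. The \emph{level} $\cl(\chi)$ of $\chi\in\Irr(G)$ is the least $\ell\ge0$ such that $\chi$ occurs in $(\omega_1+\omega_2)^\ell$. We need only the following weak form of the degree bounds in \cite[Theorem 1.5 and \S3]{GLT2}.

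\begin{theor}[Guralnick--Larsen--Tiep]\label{degree}
There is an absolute constant $c_0>0$ such that, for large $n$, every $\chi\in\Irr(G)$ satisfies $\chi(1)\ge q^{c_0n\cl(\chi)}$.
\end{theor}

\begin{defi}
The \emph{$\tau$-level} of $\chi\in\Irr(G)$ is the least $j\ge 0$ such that $\chi$ occurs in $\HC_j$. We write $\HC_j^\circ$ for the sum of the isotypic components of $\HC_j$ of $\tau$-level exactly $j$.
\end{defi}

A character $\chi$ of level $\ell$ occurs in some $\omega_1^a\omega_2^{\ell-a}$. Therefore
\begin{equation}\label{square}
\text{every constituent of $\chi\bar\chi$ has $\tau$-level at most $2\cl(\chi)$.}
\end{equation}

Now fix $j\ge1$. For $a,b\in V^j$ define the unitary \emph{Weyl operator} $P_{(a,b)}$ on $\HC_j$ by
$$(P_{(a,b)}f)(v)=\psi\Bigl(\sum_i(b_i,v_i)\Bigr)f(v+a).$$
These operators form an orthogonal basis of $\mathrm{End}(\HC_j)$ for the Hilbert--Schmidt inner product. We identify their index set with $M\otimes V$, where $M=\FF_q^j\oplus\FF_q^j$. Then $P_zP_{z'}$ is a scalar multiple of $P_{z+z'}$. For $m=(\alpha,\beta)$ and $m'=(\alpha',\beta')$ in $M$, we have more precisely
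\begin{equation}\label{weyl}
P_{m\otimes x}P_{m'\otimes x'}=\psi\bigl((\alpha\cdot\beta')(x',x)\bigr)P_{m\otimes x+m'\otimes x'},\qquad gP_{m\otimes x}g^{-1}=P_{m\otimes gx}.
\end{equation}
Give $M$ the quadratic form $Q(m)=\alpha\cdot\beta$, with polar form $B$. The commutator of $P_{m\otimes x}$ and $P_{m'\otimes x'}$ is then $\psi(B(m,m')(x',x))$.

Let $m_1,\ldots,m_d$ be a basis of a totally singular subspace of $M$, so that $d\le j$. The maps $x\mapsto P_{m_i\otimes x}$ are commuting representations of $V$. For $u\in V^d$, let $E_u$ be the projection onto the joint eigenspace on which each $P_{m_i\otimes x}$ acts as $\psi((x,u_i))$. Then $gE_ug^{-1}=E_{gu}$.

If $q$ is even and $Q(m)=a\ne0$, the operators $P_{m\otimes x}$ are commuting involutions for $x\neq 0$. Their joint eigenprojections $E_\lambda$ are indexed by $\lambda\in\Omega_a$, and $gE_\lambda g^{-1}=E_{g\lambda}$.

\begin{defi}
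An \emph{atom} is one of the following projections on $\HC_j$, for any choice of $m_1,\ldots,m_d$ or $m$ as above:
\begin{enumerate}[\rm(i)]
\item $E_u$, where $d\ge j/8$ and $u$ is linearly independent;
\item $E_\lambda$, where $q$ is even and $j\le3$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{atoms}
\begin{enumerate}[\rm(i)]
\item If $u$ is linearly dependent, then $E_u$ vanishes on $\HC_j^\circ$.
\item Let $j\le n/4$, let $Y$ have a $\delta$-spread law, and let $E$ be an atom. Then $\EE\|YEY^{-1}f\|^2\le q^{-nj/16}$ for every unit vector $f\in\HC_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\sum c_iu_i=0$ be a nontrivial relation, and put $m=(\alpha,\beta)=\sum c_im_i\ne0$. Since $(x,x)=0$, \eqref{weyl} gives $P_{m\otimes x}=\prod_iP_{m_i\otimes c_ix}$. So the image of $E_u$ lies in the space $\mathcal F$ of vectors fixed by all $P_{m\otimes x}$, and $\mathcal F$ is $G$-invariant. If $\alpha=0$, the elements of $\mathcal F$ are supported on $\{v:\sum\beta_iv_i=0\}\cong V^{j-1}$. If $\alpha_i\ne0$, they are determined by their restrictions to $\{v:v_i=0\}$. In both cases $\mathcal F$ embeds $G$-equivariantly in $\HC_{j-1}$, so it is orthogonal to $\HC_j^\circ$.

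(ii) We have $\sum_{u'}\|E_{u'}f\|^2=1$, and so $\EE\|E_{Yu}f\|^2\le\max_{u'}\PP(Yu=u')\le q^{-nd/2}$. In the same way $\EE\|E_{Y\lambda}f\|^2\le q^{-n/2}$.
\end{proof}

For a subspace $W\le M$ and $f\in\HC_j$, put
$$\pi_W(f)=\EE_{z\in W\otimes V}|\langle P_zf,f\rangle|^2.$$

\begin{lemma}\label{purity}
Let $f\in\HC_j$ with $\|f\|\le1$.
\begin{enumerate}[\rm(i)]
\item If $W'\le W$, then $\pi_W(f)\le\pi_{W'}(f)$.
\item The average of $|\langle P_zf,f\rangle|^2$ over any coset of $W\otimes V$ is at most $\pi_W(f)$.
\item If $B|_W$ is nondegenerate, then $\pi_W(f)\le q^{-n\dim W}$.
\item If $B|_W=0$, then $\pi_W(f)=\sum_E\|Ef\|^4$, where $E$ runs over the joint eigenprojections of the $P_z$ with $z\in W\otimes V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugation by the $P_z$ is a unitary action of the abelian group $M\otimes V$ on $\mathrm{End}(\HC_j)$. Let $T_W$ be the projection onto the invariants of $W\otimes V$, and let $\sigma=ff^*$. Then $\pi_W(f)=\langle T_W\sigma,\sigma\rangle=\|T_W\sigma\|_{\rm HS}^2$, and (i) follows. The average over $z_0+W\otimes V$ is $\langle T_W\sigma,P_{z_0}^{-1}(T_W\sigma)P_{z_0}\rangle$, and (ii) follows by Cauchy--Schwarz.

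In (iii), the Stone--von Neumann theorem gives $\HC_j=\mathcal S\otimes\mathcal S'$, where the $P_z$ act irreducibly on $\mathcal S$ and trivially on $\mathcal S'$, and $\dim\mathcal S=q^{n\dim W}$. Then $T_W\sigma=(\dim\mathcal S)^{-1}1\otimes\sigma'$, with $\sigma'$ positive of trace at most $1$. In (iv), $T_W\sigma=\sum_EE\sigma E$.
\end{proof}

\begin{propo}\label{flat}
Put $\theta=q^{-nj/100}$. Let $f\in\HC_j^\circ$ satisfy $\|f\|\le1$, and $\|Ef\|\le\theta$ for every atom $E$. Then $\pi_W(f)\le\theta^2$ whenever $\dim W\ge j/2$.
\end{propo}

\begin{proof}
Let $W_0$ be the radical of $B|_W$. If $\dim W/W_0\ge j/4$, apply Lemma \ref{purity}(i), (iii) to a complement of $W_0$.

Otherwise $\dim W_0>j/4$. The zeros of $Q$ in $W_0$ form a subspace $W_1$ of codimension at most $1$, and $W_1=W_0$ if $q$ is odd. If $W_1\ne0$, then $\dim W_1\ge\frac12\dim W_0>j/8$. Lemmas \ref{purity} and \ref{atoms}(i) then give
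$$\pi_W(f)\le\pi_{W_1}(f)=\sum_u\|E_uf\|^4\le\theta^2 .$$
If $W_1=0$, then $q$ is even, $\dim W_0=1$ and $j\le3$. In this case $\pi_W(f)\le\sum_\lambda\|E_\lambda f\|^4\le\theta^2$.
\end{proof}

\section{Bounds on Fourier transforms}

We first bound the high moments of a matrix coefficient under the uniform measure.

\begin{propo}\label{moment}
Let $f$ and $\theta$ be as in Proposition \ref{flat}, let $f'\in\HC_j$ be a unit vector, and let $k\ge1$ be an integer with $t:=2jk\le n/2$. Then
$$\EE_{g\in G}|\langle gf,f'\rangle|^{2k}\le q^{3t^2-nt/600}.$$
\end{propo}

\begin{proof}
(i) Let $\Phi=f^{\otimes k}\otimes\bar f^{\otimes k}\in\HC_t$, define $\Phi'$ likewise from $f'$, and let $\Pi$ be the projection onto the $G$-invariants of $\HC_t$. The moment equals $\langle\Pi\Phi,\Phi'\rangle\le\|\Pi\Phi\|$, and
$$\|\Pi\Phi\|^2=\sum_{O}|\langle\Phi,1_O\rangle|^2/|O|,$$
where $O$ runs over the orbits on $V^t$. For $R\le\FF_q^t$ and scalars $c=(c_{ab})_{a<b}$, consider the unit vector
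$$\phi_{R,c}(v)=q^{-n\dim R}\,1_{R\otimes V}(v)\,\psi\Bigl(\sum_{a<b}c_{ab}(v_a,v_b)\Bigr),$$
and let $\xi=\max_{R,c}|\langle\Phi,\phi_{R,c}\rangle|$.

By Lemma \ref{orbits}(i), $1_O$ is the product of the indicator of a condition $R(v)=R$ and the indicator of a Gram matrix. By M\"obius inversion, the first factor is a combination of at most $q^{t^2}$ functions $1_{R'\otimes V}$ with $R'\le R$. Its coefficients have absolute value $q^{\binom{\dim R/R'}2}\le q^{t^2/2}$. The second factor is an average of the phases in $\phi_{R,c}$, each multiplied by a root of unity. Hence $|\langle\Phi,1_O\rangle|\le q^{3t^2/2+n\dim R}\xi$. By Lemma \ref{orbits}(ii) this is at most $q^{2t^2}|O|^{1/2}\xi$. Summing over the orbits gives
$$\|\Pi\Phi\|\le q^{3t^2}\xi.$$

\smallskip
(ii) Fix $\phi=\phi_{R,c}$. There is a linear map $L$ on $\FF_q^t$ such that
$$\phi(v+\alpha\otimes x)=\phi(v)\,\psi\Bigl(\bigl(x,\textstyle\sum_i(L\alpha)_iv_i\bigr)\Bigr)\qquad(\alpha\in R,\ x\in V).$$
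So $\phi$ is fixed by the Weyl operators $P_{m\otimes x}$ of $\HC_t$ for all $m$ in the $t$-dimensional space
$$\Lambda=\{(\alpha,\beta):\alpha\in R,\ \beta+L\alpha\in R^\perp\}.$$
Thus $|\langle P_z\phi,\phi\rangle|=1$ for the $|V|^t$ elements $z\in\Lambda\otimes V$. Parseval's identity for the Weyl basis reads
$$|\langle\Phi,\phi\rangle|^2=|V|^{-t}\sum_z\langle P_z\Phi,\Phi\rangle\overline{\langle P_z\phi,\phi\rangle}.$$
The same identity with $\phi$ in place of $\Phi$ shows that $\langle P_z\phi,\phi\rangle=0$ for $z\notin\Lambda\otimes V$. View $\Lambda$ as a subspace of $M^{2k}$, write $z=(z_1,\ldots,z_{2k})$, and let $f_i\in\{f,\bar f\}$ be the $i$th factor of $\Phi$. We obtain
\begin{equation}\label{prod}
|\langle\Phi,\phi\rangle|^2\le\EE_{z\in\Lambda\otimes V}\prod_{i=1}^{2k}|\langle P_{z_i}f_i,f_i\rangle|.
\end{equation}

\smallskip
(iii) Let $W_i=\{m_i:m\in\Lambda,\ m_1=\cdots=m_{i-1}=0\}\le M$. Given $z_1,\ldots,z_{i-1}$, the component $z_i$ is uniform on a coset of $W_i\otimes V$. We have $\sum_i\dim W_i=2jk$ and $\dim W_i\le2j$, so at least $2k/3$ indices satisfy $\dim W_i\ge j/2$.

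For these indices, the conditional expectation of the $i$th factor in \eqref{prod} is at most $\theta$, by Lemma \ref{purity}(ii) and Proposition \ref{flat}. This applies to $\bar f$ as well, since complex conjugation takes $P_{(a,b)}$ to $P_{(a,-b)}$. The other factors are at most $1$. Integrating out $z_{2k},\ldots,z_1$ in turn, we get $\xi\le\theta^{k/3}=q^{-nt/600}$.
\end{proof}

Set $\gamma=1/15000$ and $\delta_0=\min(\gamma/2400,\,c_0\gamma/8)$.

\begin{propo}\label{low}
Let $\nu$ be $\delta_0$-spread and $1\le j\le\gamma n/2$. Then $\nu$ acts on $\HC_j^\circ$ with norm at most $2q^{-nj/1200}$.
\end{propo}

\begin{proof}
Let $Y$ have law $\nu$, let $f,f'\in\HC_j^\circ$ be unit vectors, and let $\Pi^\circ$ be the projection onto $\HC_j^\circ$. Put $f_0=f$. As long as some atom $E^{(i)}$ has $\|E^{(i)}f_i\|>\theta$, put $f_{i+1}=\Pi^\circ(f_i-E^{(i)}f_i)$. Since $\|f_{i+1}\|^2\le\|f_i\|^2-\|E^{(i)}f_i\|^2$, this process stops. It gives
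$$f=f_*+\sum_i\Pi^\circ E^{(i)}f_i,\qquad\sum_i\|E^{(i)}f_i\|\le\theta^{-1},$$
where $f_*$ satisfies the hypotheses of Proposition \ref{flat}.

The projection $\Pi^\circ$ commutes with $G$ and fixes $f'$. Hence
$$|\langle Y\Pi^\circ E^{(i)}f_i,f'\rangle|\le\|E^{(i)}f_i\|\cdot\|YE^{(i)}Y^{-1}f'\|.$$
By Lemma \ref{atoms}(ii), these terms contribute at most $\theta^{-1}q^{-nj/32}\le q^{-nj/50}$ to $\EE|\langle Yf,f'\rangle|$.

For $f_*$, choose $k$ such that $t=2jk$ lies in $[\gamma n,2\gamma n]$. Then $\delta_0n^2$ and $3t^2$ are both at most $nt/2400$. Condition (a) and Proposition \ref{moment} give
$$\EE|\langle Yf_*,f'\rangle|^{2k}\le q^{\delta_0n^2+3t^2-nt/600}\le q^{-nt/1200}.$$
By H\"older's inequality, $\EE|\langle Yf_*,f'\rangle|\le q^{-nj/1200}$.
\end{proof}

The passage from $\tau$-level to degree now yields Theorem \ref{fourier}.

\begin{proof}[Proof of Theorem \ref{fourier}]
Let $\chi\neq 1_G$ be the character of $\rho$. Suppose first that $\cl(\chi)>\gamma n/4$. Then $\chi(1)\ge q^{2\delta_0n^2}$ by Theorem \ref{degree}. The Plancherel formula gives
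$$\chi(1)\|\rho(\nu)\|^2\le|G|\sum_g\nu(g)^2\le q^{\delta_0n^2},$$
so $\|\rho(\nu)\|\le\chi(1)^{-1/4}$.

Now suppose that $\cl(\chi)\le\gamma n/4$. By \eqref{square}, all constituents of $\chi\bar\chi$ have $\tau$-level at most $\gamma n/2$. Let $f,f'$ be unit vectors, and put $\sigma=f\otimes\bar f$ and $\sigma'=f'\otimes\bar f'$. Then
$$|\langle\rho(\nu)f,f'\rangle|^2\le\sum_g\nu(g)|\langle\rho(g)f,f'\rangle|^2=\langle(\rho\otimes\bar\rho)(\nu)\sigma,\sigma'\rangle.$$
For $\varphi\in\Irr(G)$, Schur orthogonality shows that the $\varphi$-component of $\sigma$ has squared norm
$$\varphi(1)\,\EE_{g\in G}\,\overline{\varphi(g)}\,|\langle\rho(g)f,f\rangle|^2\le\varphi(1)^2/\chi(1).$$
Let $j_0=\lceil\log_q\chi(1)/(8n)\rceil\ge1$. The characters of $\tau$-level less than $j_0$ all occur in $\HC_{j_0-1}$, so they satisfy $\sum\varphi(1)^2\le q^{4n(j_0-1)}\le\chi(1)^{1/2}$. The corresponding parts of $\sigma$ and $\sigma'$ therefore have squared norm at most $\chi(1)^{-1/2}$. Proposition \ref{low} applies to the other components, and we obtain
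$$\|\rho(\nu)\|^2\le\chi(1)^{-1/2}+2q^{-nj_0/1200}\le3\chi(1)^{-1/9600}.$$
Since $\chi(1)\ge q^{c_0n}$, the theorem follows for large $n$.
\end{proof}

\section{Entropy of brickwork circuits}

In this section $k$ is a large integer, and $n$ is large in terms of $k$. Put $N=\lfloor n/k\rfloor$ and $\CL=\{k,2k,\ldots,(N-1)k\}$. A \emph{flag} is a chain $\Phi=(\Phi_c)_{c\in\CL}$ of subspaces of $V$ with $\dim\Phi_c=2c$. The subspaces may be degenerate. The flag of $z\in G$ is $(zF_c)_{c\in\CL}$. For $z,z'\in G$, put
$$\Delta(z,z')=\max\{\dim(zF_i\cap z'F_{i'}):i+i'\le n\}.$$

\begin{lemma}\label{cell}
Let $\Phi,\Phi'$ be the flags of $z,z'\in G$, and let $\Delta'=\Delta(z,z')+8k$. The orbit of $\Phi'$ under the stabilizer of $\Phi$ in $\GL(V)$ has at least $q^{n(2n-1)-4n\Delta'}$ elements.
\end{lemma}

\begin{proof}
Choose a Borel subgroup of $\GL(V)$ that fixes $\Phi$. The orbit of $\Phi'$ under it is a Schubert cell, with $q^{\mathrm{inv}(w)}$ elements for some permutation $w$ of $\{1,\ldots,2n\}$. Moreover, the function $r(x,y)=\#\{i\le x:w(i)\le y\}$ satisfies $r(2c',2c)=\dim(\Phi_c\cap\Phi'_{c'})$ for $c,c'\in\CL$. Rounding $x$ and $y$ down to $2\CL\cup\{0\}$ shows that $r(x,y)\le\Delta'$ when $x+y\le2n$. Hence $r(x,y)\le\Delta'+(x+y-2n)_+$ for all $x,y$.

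Put $e_i=i+w(i)-2n-1$, so that $\sum_ie_i=0$. Then
$$\sum_i(e_i)_+=\sum_i(-e_i)_+=\sum_{x=1}^{2n}r(x,2n-x)\le2n\Delta'.$$
The number of pairs not inverted by $w$ is $\sum_ir(i-1,w(i))\le2n\Delta'+\sum_i(e_i)_+\le4n\Delta'$.
\end{proof}

Next we cut the circuit into diamonds. Give the gate on bond $i$ in layer $t$ the coordinates $(a,b)=((t+i)/2,(t-i)/2)$. Two gates on equal or adjacent bonds are comparable in the coordinatewise order, and all other pairs commute. So the gates may be multiplied in any order that extends the coordinatewise order.

A \emph{tile} is the set of gates with given values $a'=\lfloor a/k\rfloor$ and $b'=\lfloor b/k\rfloor$. Its \emph{row} is $a'+b'$, and its \emph{centre} is $c=k(a'-b')$. We multiply the gates row by row, within a row tile by tile, and within a tile layer by layer. The following facts are immediate from the definitions.
\begin{itemize}
\item A gate in layer $t$ lies in a row $s$ with $t/k-2<s\le t/k$.
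\item The bonds of a tile lie strictly between $c-k$ and $c+k$. Different tiles in one row act on disjoint sets of sites.
\item Multiplying $z$ on the right by a tile changes no member of its flag, except $zF_c$ when $c\in\CL$.
\end{itemize}
Call a tile in a row $s\ge1$ \emph{interior} if $k\le c\le(N-2)k$. It has a gate on every bond strictly between $c-k$ and $c+k$. The groups of these gates generate the \emph{block group} of the tile,
$$K=\Sp(V_{c-k+1}\oplus\cdots\oplus V_{c+k}).$$

A \emph{window} is a set of $S:=\lceil t_0/k\rceil+4$ consecutive rows with positive indices. It contains $t_0$ consecutive complete layers, and it has $O(n^2/k^2)$ tiles and $O(n^2)$ gates. To \emph{refresh} after an interior tile is to multiply the current element on the right by a new uniform element of its block group.

\begin{lemma}\label{refresh}
Start at any $z\in G$ and multiply by the tiles of a window. After each interior tile, refresh with a probability that may depend on the tile and on the current element. Then the final element $z'$ satisfies
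$$\EE\,q^{\Delta(z,z')}\le5(n+1)^22^S.$$
\end{lemma}

\begin{proof}
Fix $i$, and put $y_m=|zF_i\cap xF_m|$ for $0\le m\le n$, where $x$ is the current element. By \eqref{avg}, a gate on bond $m$ replaces $\EE y_m$ by $(q^2\EE y_{m-1}+\EE y_{m+1})/(q^2+1)$ and leaves the other coordinates unchanged. This is a linear map with nonnegative coefficients.

A refresh changes only the $y_m$ with $l<m<r$, where $l=c-k$ and $r=c+k$. By \eqref{avg}, the conditional expectation of the new $y_m$ is at most $y_l+q^{-2(r-m)}y_r$. Each of these two terms is at most the old $y_m$.

No tile reads a coordinate that is changed by another tile of the same row. So each row multiplies the vector $(\EE y_m)$ by at most $2$, coordinatewise, compared with the same row without refreshes. Let $X$ be the product of the gates of the window. For $i+m\le n$, Lemma \ref{one} gives
$$\EE|zF_i\cap z'F_m|\le2^S\,\EE|F_i\cap XF_m|\le2^S(1+4q^{2i+2m-2n})\le5\cdot2^S.$$
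Now sum over $i$ and $m$.
\end{proof}

We come to the main result of the section.

\begin{proof}[Proof of Theorem \ref{dense}]
Let $J$ be a large integer, let $n$ be large in terms of $k$ and $J$, and let $t\ge k(JS+2)=O(Jn)$. Assuming that $\mu_t(A)\ge e^{-n/k}$, we will prove that
\begin{equation}\label{goal}
\log_q|A|\ge2n^2-O(n^2/k)-O_k(n^2/\sqrt J)-O_k(n).
\end{equation}
Since $|G|\le q^{2n^2+n}$, the theorem follows by choosing first $k$ and then $J$.

\smallskip
(i) \emph{Conditioning on $A$.} Write $X_t=X'ZX''$ with independent factors, where $Z$ is the product of rows $1,\ldots,JS$. After replacing $A$ by a two-sided translate, we may assume that $\PP(Z\in A)\ge e^{-n/k}$. Condition on the event $Z\in A$.

Let $Z_s$ be the product of the first $s$ gates of $Z$, and let $p_s$ be its conditional law. Let $K_s$ be the group $G_i$ from which the $s$th gate is drawn. The event depends only on the final product, so $(Z_s)$ is still a Markov chain, with $Z_s\in Z_{s-1}K_s$. Let $\kappa_s$ be the expected relative entropy of the $s$th gate, given $Z_{s-1}$, with respect to $\UB_{K_s}$. By the chain rule,
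\begin{equation}\label{kappa}
\sum_s\kappa_s=-\log\PP(Z\in A)\le n/k.
\end{equation}

Put $\bar p_s=p_{s-1}*\UB_{K_s}=p_s*\UB_{K_s}$. Data processing gives $D(p_s\|\bar p_s)\le\kappa_s$. By \eqref{coset},
$$H(p_s)-H(p_{s-1})=D(p_{s-1}\|\bar p_s)-D(p_s\|\bar p_s)\ge-\kappa_s.$$
The last of the measures $p_s$ is supported on $A$, so
\begin{equation}\label{size}
\log|A|\ge H(p_s)-n/k\quad\text{for every }s.
\end{equation}
Also $\eta_s:=D(p_{s-1}\|\bar p_s)+D(p_s\|\bar p_s)$ is at most $H(p_s)-H(p_{s-1})+2\kappa_s$. Hence $\sum_s\eta_s=O(n^2)$. The $JS$ rows form $J$ windows, and we fix one on which $\sum\eta_s=O(n^2/J)$. By Cauchy--Schwarz,
\begin{equation}\label{quiet}
\sum_{s\text{ in the window}}\sqrt{\eta_s}=O(n^2/\sqrt J).
\end{equation}

\smallskip
(ii) \emph{Refreshing without changing the law.} Consider an interior tile of this window, with block group $K$. Let $p$ be the law $p_s$ at the end of the tile, and let $\zeta=\sum\sqrt{2\eta_s}$, summed over the gates of the tile.

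By Pinsker's inequality, both $p_{s-1}$ and $p_s$ are within $\sqrt{2\eta_s}$ of $\bar p_s$ in $\ell^1$. So $\|p-\bar p_s\|_1\le2\zeta$ for each gate $s$ of the tile. Since $\bar p_s$ is right $K_s$-invariant, right translation by an element of $K_s$ moves $p$ by at most $4\zeta$. These groups generate $K$, so any element of $K$ moves $p$ by at most $4|K|\zeta$. Therefore
$$p^\circ(x):=\min_{h\in K}p(xh)$$
is a right $K$-invariant measure of mass at least $1-4|K|^2\zeta$.

Define a new chain, with law $\mathbf P$, as follows. Start with the law $p_s$ at the beginning of the window, and use the transition probabilities of $(Z_s)$. After each interior tile, refresh with probability $p^\circ(x)/p(x)$, where $x$ is the current element and $0/0=0$. This turns $p$ into $(p-p^\circ)+p^\circ*\UB_K=p$. So the new chain still has law $p_s$ after each gate $s$. By \eqref{quiet}, the expected number of interior tiles that are not refreshed is $O_k(n^2/\sqrt J)$.

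\smallskip
(iii) \emph{The endpoints are almost in general position.} Let $z$ and $z'$ be the first and last elements of the new chain. Let $\mathbf Q$ be the law of the chain with the same initial distribution and the same refresh probabilities, but with uniform gates. Under $\mathbf P$, the element before gate $s$ has law $p_{s-1}$. So the chain rule and \eqref{kappa} give $D(\mathbf P\|\mathbf Q)\le\sum_s\kappa_s\le n/k$. By \eqref{dv} and Lemma \ref{refresh},
\begin{equation}\label{delta}
\EE_{\mathbf P}\Delta(z,z')\le\frac{n/k+\log(5(n+1)^22^S)}{\log q}=O(n/k).
\end{equation}

\smallskip
(iv) \emph{Comparison with a walk on all flags.} Let the window have $R$ tiles. Let $\Phi^0$ be the flag of $z$, and let $\Phi^r$ be the flag of the new chain after the $r$th tile and its refresh, if there is one.

Define a reference walk on the set of all flags, starting from $\Phi^0$. If the $r$th tile has centre $c\in\CL$, then step $r$ replaces $\Phi_c$ by a uniformly random $2c$-dimensional subspace lying between its neighbours in the flag. Otherwise step $r$ does nothing. The number $N_r$ of choices at step $r$ does not depend on the flag. Every possible path $(\Phi^1,\ldots,\Phi^R)$ has reference probability $\prod_rN_r^{-1}$. Its law therefore has relative entropy
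$$\mathcal D=\sum_{r=1}^R\bigl(\log N_r-H(\Phi^r\mid\Phi^0,\ldots,\Phi^{r-1})\bigr)$$
with respect to the reference walk.

For an interior tile, $N_r=\binom{4k}{2k}_q\le4q^{4k^2}$. Given the whole past and the decision to refresh, $\Phi^r$ is uniform on a set of $|\Sp_{4k}(q)|/|\Sp_{2k}(q)|^2\ge q^{4k^2}$ flags. So the $r$th summand is at most
$$\log4+4k^2\log q\cdot\mathbf P(\text{no refresh}).$$
There are $O(S)$ other tiles, and each contributes $O(k^2)$. By (ii),
\begin{equation}\label{kl}
\mathcal D=O(n^2/k^2)+O_k(n^2/\sqrt J)+O_k(n).
\end{equation}

\smallskip
(v) \emph{Conclusion.} Let $\mathcal K(\Phi,\Phi')$ be the probability that the reference walk goes from $\Phi$ to $\Phi'$ in its $R$ steps. Data processing gives
$$\EE_{\mathbf P}\bigl[-\log\mathcal K(\Phi^0,\Phi^R)\bigr]-H(\Phi^R\mid\Phi^0)\le\mathcal D.$$
The reference walk is $\GL(V)$-equivariant, so $\mathcal K(\Phi,\cdot)$ is constant on the orbits of the stabilizer of $\Phi$. By Lemma \ref{cell},
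$$-\log_q\mathcal K(\Phi^0,\Phi^R)\ge n(2n-1)-4n(\Delta(z,z')+8k).$$
Finally $H(z')\ge H(\Phi^R\mid\Phi^0)$, and the law of $z'$ is one of the $p_s$. Now \eqref{goal} follows from \eqref{size}, \eqref{delta} and \eqref{kl}.
\end{proof}

\section{Mixing of brickwork circuits}

\subsection{Construction of a spread measure}
Put $\delta=\delta_0/5$. Fix an even $T=O(n)$ such that Theorem \ref{dense} applies to $\mu_T$ with this $\delta$. Call a probability measure $\sigma$ on $G$ a \emph{piece} if there are a subspace $E\le V$ of dimension at most $3\delta n$ and a map $\iota:E\to V$ such that
\begin{itemize}
\item $\sigma$ is supported on $\{x:x|_E=\iota\}$, and $\sigma(x)\le q^{\delta_0n^2}/|G|$ for all $x$;
\item $\sigma\{x:x|_U=\iota'\}\le q^{-n\dim U/(U\cap E)}$ for every subspace $U$ with $\dim U\le n/4$ and every map $\iota':U\to V$.
\end{itemize}
The greedy argument in the next proof is the spread approximation of Kupavskii and Zakharov \cite{KZ}.

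\begin{lemma}\label{pieces}
For large $n$, $\mu_T$ dominates a nonnegative combination of pieces of total mass $1-e^{-\Omega(n)}$.
\end{lemma}

\begin{proof}
The set where $\mu_T(x)>q^{\delta n^2}/|G|$ has at most $q^{-\delta n^2}|G|$ elements. By Theorem \ref{dense} it has mass $e^{-\Omega(n)}$, and we discard it.

Let $\mu$ be the part of $\mu_T$ that remains at some stage, and suppose that its mass is at least $q^{-n}$. Among all pairs $(E,\iota)$ with $e=\dim E\le n/2$, choose one that maximizes $q^{ne}\mu\{x:x|_E=\iota\}$. Taking $E=0$ shows that the maximum is at least $q^{-n}$. By Lemma \ref{orbits}(ii), it is at most
$$q^{ne+\delta n^2-2ne+e^2}\le q^{\delta n^2-ne/2}.$$
So $e\le2\delta n+2\le3\delta n$.

Let $\sigma$ be the normalized restriction of $\mu$ to $\{x:x|_E=\iota\}$. This set has mass at least $q^{-n-3\delta n^2}$, so $\sigma(x)\le q^{5\delta n^2}/|G|$. Comparing $E$ with $E+U$ in the maximization gives the second property of a piece. Remove this restriction from $\mu$, and repeat until the remaining mass is less than $q^{-n}$.
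\end{proof}

\begin{propo}\label{spread}
For large $n$, there is a $\delta_0$-spread measure $\nu$ with $\mu_{2T+t_0}\ge(1-e^{-\Omega(n)})\nu$.
\end{propo}

\begin{proof}
We have $\mu_{2T+t_0}=\mu_T*\mu_{t_0}*\mu_T$, and a mixture of $\delta_0$-spread measures is $\delta_0$-spread. By Lemma \ref{pieces}, it is enough to treat $\sigma_1*\mu_{t_0}*\sigma_2$, where $\sigma_i$ is a piece with data $(E_i,\iota_i)$.

Let $x_1,g,x_2$ be independent, with laws $\sigma_1,\mu_{t_0},\sigma_2$. By Lemma \ref{one}, the event
$$g\iota_2(E_2)\cap E_1=0$$
fails with probability at most $4q^{6\delta n-2n}\le q^{-n}$. Condition $g$ on this event. We claim that the law of $Y=x_1gx_2$ is then $\delta_0$-spread.

Condition (a) is inherited from $\sigma_1$. For (c), fix $x_1$ and $x_2$; then Lemma \ref{one} gives the bound $8q^{-2n}$. For (b), let $U$ be the span of the given $d$-tuple, and put $U_0=U\cap E_2$. If $\dim U_0\le d/2$, fix $x_1$ and $g$. Prescribing $Y|_U$ then prescribes $x_2|_U$, and this has probability at most $q^{-nd/2}$. If $\dim U_0>d/2$, fix $g$ and $x_2$. Prescribing $Y|_U$ then prescribes $x_1$ on $g\iota_2(U_0)$. This subspace meets $E_1$ trivially, so the probability is again at most $q^{-nd/2}$.
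\end{proof}

\subsection{The mixing time}

\begin{proof}[Proof of Theorem \ref{main}]
(i) For fixed $n$, the walk driven by $\mu_2$ is irreducible and aperiodic, so it converges exponentially. We may therefore assume that $n$ is large.

Take $\nu$ from Proposition \ref{spread}. The number of irreducible characters of level $\ell$ is at most $(\omega_1(1)+\omega_2(1))^\ell\le q^{3n\ell}$. Let $m$ be a sufficiently large absolute constant. Fourier inversion and Theorems \ref{fourier} and \ref{degree} give
$$\bigl||G|\nu^{*m}(g)-1\bigr|\le\sum_{\chi\ne1_G}\chi(1)^{2-m/10^5}\le\sum_{\ell\ge1}q^{3n\ell-c_0n\ell(m/10^5-2)}\le q^{-n}$$
for all $g\in G$. So $t_1:=m(2T+t_0)=O(n)$ satisfies $\mu_{t_1}\ge(1-e^{-c'n})\UB_G$ for some $c'>0$. Convolving $\UB_G$ with any probability measure gives $\UB_G$. Hence $\mu_t\ge(1-e^{-c'n\lfloor t/t_1\rfloor})\UB_G$ for all $t$, and (i) follows.

\smallskip
(ii) If $t\le n-2$, then $X_tF_1\subseteq F_{t+1}\subseteq F_{n-1}$. A uniform $g\in G$ satisfies $gF_1\subseteq F_{n-1}$ with probability at most $q^{-2}$. This gives the first bound.

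For the second, put $D_i(t)=\EE|F_1\cap X_tF_i|-\EE|F_1\cap gF_i|$. Then $D_0=D_n=0$, and $D_i(0)\ge q^2-2\ge1$ for $0<i<n$. By \eqref{avg}, a gate on bond $i$ replaces $D_i$ by $(q^2D_{i-1}+D_{i+1})/(q^2+1)$. Since $n\ge3$, induction gives $D_i(t)\ge(q^2+1)^{-t}$ for $0<i<n$. Finally $D_1(t)\le q^2d(t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cliff}]
Modulo scalars, the Clifford group is an extension of $\Sp_{2n}(2)$ by the normal subgroup of Pauli operators, and the circuit projects to $X_t$. Each qubit meets a gate in one of the first two layers, and the first such gate absorbs the Pauli operators on that qubit. So for $t\ge2$ the law of the circuit is constant on cosets of the Pauli group, and its distance from uniform equals $d(t)$. For $t<2$ that distance is at least $d(t)$.
\end{proof}

\subsection{Closing remarks}
The following example shows that the rare event in Theorem \ref{dense} has to be removed. It also shows that the lower bound on $\mu_t(g)$ in Theorem \ref{main}(i) has no matching upper bound at linear depth.

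\begin{examp}\label{l2}
Let $m=\lfloor n/2\rfloor$ and $K=\Sp(F_m)\times\Sp(F_m^\perp)$. The index of $K$ in $G$ is at least $q^{4m(n-m)}\ge q^{n^2-1}$. With probability at least $q^{-10t}$, every gate on bond $m$ is the identity, and then $X_t\in K$. By Cauchy--Schwarz,
$$|G|\sum_g\mu_t(g)^2\ge[G:K]\,\mu_t(K)^2\ge q^{n^2-1-20t}.$$
So mixing in $L^2$ needs depth at least $n^2/20-O(1)$.
\end{examp}

\begin{remar}
The constant $C$ produced by our proof is very large, mainly because of the factor $|K|^2$ in part (ii) of the proof of Theorem \ref{dense}. Theorem \ref{main} shows that $d(t)$ falls from at least $3/4$ to $o(1)$ between depths $n-2$ and $Cn$. We have not determined whether there is a cutoff in this range.
\end{remar}

\begin{thebibliography}{EvKL}
\bibitem[BaH]{BaH} T. Baer and J. Haah, Random unitary circuits with constant spectral gap, arXiv:2607.20919.
\bibitem[BH]{BH} A. Ben-Hamou, Mixing time of a matrix random walk generated by elementary transvections, arXiv:2503.08185.
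\bibitem[BM]{BM} S. Bravyi and D. Maslov, Hadamard-free circuits expose the structure of the Clifford group, \emph{IEEE Trans. Inform. Theory} \textbf{67} (2021).
\bibitem[CT]{CT} T. M. Cover and J. A. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.
\bibitem[DR]{DR} P. Diaconis and A. Ram, Analysis of systematic scan Metropolis algorithms using Iwahori--Hecke algebra techniques, \emph{Michigan Math. J.} \textbf{48} (2000).
\bibitem[DLT]{DLT} D. P. DiVincenzo, D. W. Leung and B. M. Terhal, Quantum data hiding, \emph{IEEE Trans. Inform. Theory} \textbf{48} (2002).
\bibitem[ElKL]{ElKL} D. Ellis, G. Kindler and N. Lifshitz, An analogue of Bonami's lemma for functions on spaces of linear maps, and 2-2 games, \emph{Proc. STOC} (2023).
\bibitem[EvKL]{EvKL} S. Evra, G. Kindler and N. Lifshitz, Polynomial Bogolyubov for special linear groups via tensor rank, preprint (2024).
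\bibitem[GNW]{GNW} D. Gross, S. Nezami and M. Walter, Schur--Weyl duality for the Clifford group with applications, \emph{Comm. Math. Phys.} \textbf{385} (2021).
\bibitem[GLT1]{GLT1} R. M. Guralnick, M. Larsen and P. H. Tiep, Character levels and character bounds, \emph{Forum Math. Pi} \textbf{8} (2020), e2.
\bibitem[GLT2]{GLT2} R. M. Guralnick, M. Larsen and P. H. Tiep, Character levels and character bounds for finite classical groups, \emph{Invent. Math.} \textbf{235} (2024).
\bibitem[GH]{GH} S. Gurevich and R. Howe, Rank and duality in representation theory, \emph{Jpn. J. Math.} \textbf{15} (2020).
\bibitem[H]{H} J. Haferkamp, Random quantum circuits are approximate unitary $t$-designs in depth $O(nt^{5+o(1)})$, \emph{Quantum} \textbf{6} (2022), 795.
\bibitem[HJ]{HJ} N. Hunter-Jones, Unitary designs from statistical mechanics in random quantum circuits, arXiv:1905.12053.
\bibitem[KV]{KV} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} \textbf{11} (1983).
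\bibitem[KZ]{KZ} A. Kupavskii and D. Zakharov, Spread approximations for forbidden intersections problems, \emph{Adv. Math.} \textbf{445} (2024).
\bibitem[NVH]{NVH} A. Nahum, S. Vijay and J. Haah, Operator spreading in random unitary circuits, \emph{Phys. Rev. X} \textbf{8} (2018), 021014.
\bibitem[PeS]{PeS} Y. Peres and A. Sly, Mixing of the upper triangular matrix walk, \emph{Probab. Theory Related Fields} \textbf{156} (2013).
\bibitem[PiS]{PiS} N. Pillai and A. Smith, Mixing on $k$ columns of the transvection walk, arXiv:2605.27212.
\end{thebibliography}
\end{document}
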